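\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[$L^p$ solvability]{$L^p$ solvability for differential operators with constant coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that H\"ormander's inequality $\|u\|_p\le C\|P(D)u\|_p$ holds on bounded subsets of $\rr^n$, $n\ge4$, for every polynomial $P\ne0$ when $\frac{2(n-1)}{n+2}<p\le2$, and that this exponent cannot be lowered. The range is larger than $L^p$ bounds for fundamental solutions can give. The proof combines Bourgain--Demeter decoupling, a classification of translation invariant spaces of polynomials, and $L^2$ estimates.
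\end{abstract}
\maketitle

\section{Introduction}

Let $P$ be a nonzero polynomial on $\rr^n$ with complex coefficients, let $D=-i\pa$, and let $X\subset\rr^n$ be bounded, open and nonempty. Consider the estimate
\begin{equation}\label{main}
\|u\|_p\le C(P,X,p)\|P(D)u\|_p,\qquad u\in C_c^\infty(X).
\end{equation}
For $p=2$ this is H\"ormander's inequality \cite{Ho55}, which requires no assumption on $P$. We determine, apart from endpoints, the exponents that share this property.

\begin{thm}\label{lower}
Let $n\ge4$ and $\frac{2(n-1)}{n+2}<p\le2$. Then \eqref{main} holds for every $P\ne0$.
\end{thm}

For $1<p<\infty$, the Hahn--Banach theorem and the uniform boundedness principle show that \eqref{main} is equivalent to solvability of the transposed equation in $L^{p'}(X)$. Theorem \ref{lower} is thus an existence theorem.

\begin{cor}\label{solve}
Let $n\ge4$ and $2\le q<\frac{2(n-1)}{n-4}$, the right side being $\infty$ if $n=4$. For every $P\neq0$ and $f\in L^q(X)$ there is $u\in L^q(X)$ with $P(D)u=f$ in $X$.
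\end{cor}

The remaining cases are easier and are a by-product of the proof.

\begin{thm}\label{upper}
Inequality \eqref{main} holds for every $P\ne0$ if $n\ge4$ and $2\le p<\frac{2n}{n-3}$, and also if $n\le3$ and $1<p<\infty$.
\end{thm}

\begin{prop}\label{sharp}
Let $n\ge4$. If $1\le p<\frac{2(n-1)}{n+2}$ or $p>\frac{2n}{n-3}$, then \eqref{main} fails for an operator of order two.
\end{prop}

We do not decide the two endpoints. Note that the range is not symmetric under duality. If convolution with a fundamental solution is locally bounded on $L^p$, then \eqref{main} holds for both $p$ and $p'$. Hence for $\frac{2(n-1)}{n+2}<p<\frac{2n}{n+3}$ the inequality holds for all $P$, although some $P$ have no such fundamental solution.

\subsection{Background}
Solvability in distributions is the theorem of Ehrenpreis \cite{Eh} and Malgrange \cite{Ma}. The $L^2$ theory rests on Plancherel's theorem, and the classical results for $p\ne2$ are largely negative. Littman \cite{Li} showed that \eqref{main} fails for the wave operator when $n$ and $p$ are large. Kenig and Tomas \cite{KT} found bounded reciprocals of polynomials that are $L^p$ multipliers only for $p=2$. H\"ormander \cite{Ho99} showed that in high dimensions even a hypoelliptic operator need not have a locally integrable fundamental solution. We know of no published result that gives \eqref{main} for all $P$ when $n\ge4$ and $p\ne2$.

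Our main analytic tool is decoupling, introduced by Wolff \cite{Wo}, in the form proved by Bourgain and Demeter \cite{BD}. We iterate it by the method of Pramanik and Seeger \cite{PS}. Inductions on scales that are uniform over polynomials of bounded degree were used for surfaces in $\rr^3$ by Li and Yang \cite{LY} and by Guth, Maldague and Oh \cite{GMO}. The induction here bounds a multiplier norm by Jacobians of the defining polynomials.

\subsection{A Model Case}\label{model}
Let $P(D)=D_t+|D_x|^2$ on $\rr^d\times\rr$, let $f=P(D)u$, and put $\theta=\frac1p-\frac12>0$. As $u$ has compact support, Duhamel's formula expresses $u(t)$ through the past of $f$, and also through its future. Pairing the two expressions and using the dispersive estimate gives
\begin{align*}
\|u(t)\|_2^2&\lesssim\iint_{s,s'>0}(s+s')^{-d\theta}\|f(t-s)\|_p\|f(t+s')\|_p\,ds\,ds'\\
&\le\Big(\int|s|^{-d\theta/2}\|f(t+s)\|_p\,ds\Big)^2.
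\end{align*}
So \eqref{main} holds if $d\theta<2$. This argument fails if one variable is used to damp the waves, which is the source of the exponent in Theorem \ref{lower}. We show that every operator either admits a version of this argument or satisfies multiplier bounds that are better by one dimension.

Section \ref{algebra} proves the algebraic form of this alternative, and Section \ref{examples} proves Proposition \ref{sharp}. Section \ref{decomp} states the multiplier estimates. Sections \ref{L2} and \ref{dec} contain the $L^2$ and decoupling arguments, and Section \ref{end} deduces the theorems.

\subsection{Notation}
For a polynomial $q$ put $\wt q=(\sum_\alpha|\pa^\alpha q|^2)^{1/2}$. We write $\|m\|_{M_p}$ for the norm of $m(D)$ on $L^p$, and $\pa_e$ for differentiation along a vector $e$. The vectors dual to coordinates $\xi_i$ are $e_i$. Constants implicit in $\lesssim$ and $\simeq$ never depend on the scales $M,R,\sigma$.

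\section{The Space of Derivatives}\label{algebra}

Call a finite-dimensional space $\cQ$ of real polynomials \emph{invariant} if it contains $1$ and is closed under differentiation. Let $v(\cQ)$, its number of variables, be the least number of linear forms needed to express its elements. The constant coefficient operators, restricted to $\cQ$, form an algebra which is dual to $\cQ$ under $(A,q)\mapsto Aq(0)$. This is Macaulay's duality; compare \cite{HT}.

Linear coordinates $\xi_1,\dots,\xi_d$ are \emph{triangular} for $\cQ$ if $\cQ\subset\rr[\xi_1,\dots,\xi_d]$ and $\cQ$ contains polynomials
\begin{equation}\label{tri}
u_i=\xi_i+h_i(\xi_1,\dots,\xi_{i-1}),\qquad 1\le i\le d.
\end{equation}
Such coordinates exist, and they extend to any larger invariant space. Indeed, if $q$ has least degree among the elements outside $\rr[\xi_1,\dots,\xi_i]$, then its gradient depends only on $\xi_1,\dots,\xi_i$. So $q$ is a new linear form plus a polynomial in those variables. In particular $\dim\cQ-v(\cQ)$ is nondecreasing in $\cQ$.

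\begin{defn}
A real polynomial $G$ on $\rr^d$ is a \emph{Cayley polynomial} if $1,\pa_1G,\dots,\pa_dG$ are a basis of an invariant space $\cT_G$.
\end{defn}

Examples are nondegenerate quadratic forms, $\xi_1\xi_2+\xi_1^3$, and the graphing functions of the hypersurfaces in \cite{EE}. Note that $v(\cT_G)=d$, since $\pa_e\cT_G=0$ would make $\pa_eG$ constant.

\begin{lem}\label{cayley}
Let $G$ be a Cayley polynomial on $\rr^d$.

\textup{(a)} Either $G$ is a nondegenerate quadratic, or $\cT_G$ has triangular coordinates such that $\pa_dG=\xi_1+c$, $\pa_d\cT_G\subset\rr$, and $\pa_d$ annihilates the linear forms in $\cT_G$.

\textup{(b)} If $s\ne0$ and $q\in\cT_G$, the Fourier transform of $e^{i(sG+q)}$ is a function of modulus $c_G|s|^{-d/2}$.
\end{lem}

\begin{proof}
Start the triangular coordinates with a basis of the linear forms in $\cT_G=\spn(1,u_1,\dots,u_d)$. If $G$ is not quadratic, $\pa_d$ annihilates these forms. Since $\pa_d\cT_G\subset\rr$, the function $\pa_dG$ is affine and nonconstant. Taking its linear part as $\xi_1$ gives (a).

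Write $q=\pa_eG+c$. Then $\nabla(sG+q)=(s+\pa_e)\nabla G$, and $\pa_eu_i\in\spn(1,u_1,\dots,u_{i-1})$. So $sG+q$ is a Cayley polynomial with constant Hessian determinant $s^d\det\Hess G$. It now suffices to show that the transform of $e^{iG}$ has modulus $(2\pi)^{d/2}|\det\Hess G|^{-1/2}$. This is standard for quadratics. Otherwise $G=\xi_d(\xi_1+c)+G'(\xi_1,\dots,\xi_{d-1})$, and transforming in $\xi_d$ gives a delta function which fixes $\xi_1$. For fixed $\xi_1$ the functions $1,\pa_2G',\dots,\pa_{d-1}G'$ have the same span as $1,u_2,\dots,u_{d-1}$. Thus $G'$ is a Cayley polynomial in $d-2$ variables, with the same Hessian determinant as $G$ up to sign, and induction applies.
\end{proof}

Let $\cP$ be the invariant space spanned by the real and imaginary parts of all $\pa^\alpha P$. Then $\wt q\lesssim\wt P$ for $q\in\cP$. In the rest of this section $v(\cP)=n\ge4$.

\begin{defn}
$P$ is \emph{exceptional} if, after a linear change of variables, a complex translation and multiplication by a constant, it equals $H(\xi_1,\dots,\xi_n)$ or $\xi_n+H(\xi_1,\dots,\xi_{n-1})$. Here $H$ is either $G_0+c$ or $h(\xi_1)+G_0(\xi_2,\xi_3,\dots)$, where $G_0$ is a Cayley polynomial, $c\in\mathbb C$, $\deg h=j+1\ge3$, and $\deg\operatorname{Im}h\le j-1$.
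\end{defn}

\begin{defn}
In triangular coordinates for $\cP$, an $i$-th \emph{width} is a function $\rho_i=\wt q/\wt{\pa_iq}$, where $q\in\rr[\xi_1,\dots,\xi_i]$ and $\pa_iq\ne0$. The space $\cP$ is \emph{thin} if there are finitely many triangular coordinate systems with a common $e_n$, and finitely many widths, with this property: at each $\xi$, three of the widths, belonging to one system and with distinct indices less than $n$, have product $\lesssim\wt P(\xi)^2$.
\end{defn}

The $u_i$ give widths $\lesssim\wt P$. So two widths with product $\lesssim\wt P$ and distinct indices less than $n$ also suffice.

\begin{prop}\label{class}
Either $P$ is exceptional, or $\cP$ is thin, or one of the following holds in suitable triangular coordinates.
\begin{itemize}
\item[(S)] $\pa_n\cP\subset\rr$, $\xi_1^j\in\cP$ for some $j\ge1$, and either \textup{(a)} $\pa_{n-1}\cP\subset\rr$, or \textup{(b)} $\pa_1\cP\subset\spn(1,\dots,\xi_1^{j-1})$, or \textup{(c)} $j\ge2$ and $\pa_{n-1}\cP\subset\spn(1,\xi_1)$.
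\item[(J)] $u_i=\xi_i$ for $i\le b$, where $b\ge2$, and there are $G_1,G_2\in\cP$ as follows. Wherever $A=|(\xi_1,\dots,\xi_b)|$ is large, there are $i,i'\le b$ such that the Jacobian matrices of $(G_1,G_2,\xi_i,\xi_{i'})$ with respect to $\xi$ and with respect to $u$ each have a $4\times4$ minor of size $\gtrsim A^2$.
\end{itemize}
\end{prop}

\begin{proof}
If $\cP$ contains the square of a nonzero linear form, call the form $\xi_1$, use it as first coordinate, and let $\cK=\cP\cap\rr[\xi_1]=\spn(1,\dots,\xi_1^j)$, so that $j\ge2$. Otherwise let $\cK=\rr$ and $j=1$. An invariant space $\cQ\supset\cK$ has $\dim\cQ\ge j+v(\cQ)$. Call it \emph{tight} if equality holds. A tight space $\cT$ on $\rr^{v(\cT)}$ has three properties.
\begin{itemize}
\item[(i)] Invariant spaces between $\cK$ and $\cT$ are tight.
\item[(ii)] Independent vectors $e$ with $\pa_e\cT\subset\rr$ can serve, in any order, as the last vectors of a triangular system.
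\item[(iii)] An operator that annihilates $\cK$ acts on $\cT$ as some $\pa_e$.
\end{itemize}
Here (i) follows from the monotonicity of $\dim\cQ-v(\cQ)$. By (i), the joint kernel of $a$ derivatives as in (ii) has codimension $a$ and $v(\cT)-a$ variables, which gives (ii). For (iii), the operators in question form a space of dimension $\dim\cT/\cK$, and so do the $\pa_e$ that annihilate $\cK$.

For $\cQ\supsetneq\cK$ put $\cQ^\flat=\cK+\sum_i\pa_i\cQ$. By nilpotency this is a proper subspace. Likewise, if $\cQ=\cQ^\flat+\rr G$, then $\cQ^\flat$ is spanned by $\cK$ and the derivatives of $G$ of positive order.

\emph{Step 1.} Suppose $\cT$ is tight on $\rr^d$, $d=v(\cT)$, and is spanned by $\cK$ and the derivatives of positive order of a polynomial $G$ on $\rr^d$. If $e\ne0$ and $\pa_e\cK=0$, then $\pa_eG$ is nonconstant. So for $j=1$, $G$ is a Cayley polynomial. For $j\ge2$ we claim that either
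\begin{equation}\label{split}
G=h(\xi_1)+G_0(\xi_2,\dots,\xi_d),\qquad \deg h\le j+1,\quad G_0\text{ Cayley},
\end{equation}
in suitable coordinates, or there is $e$ with
\begin{equation}\label{kp}
\pa_eG=\xi_1+c,\qquad\pa_e\xi_1=0,\qquad \pa_e\cT\subset\rr.
\end{equation}
Since $\dim\cT/\cK=d-1$, some $\eta\ne0$ has $\pa_\eta G\in\cK$. If $\eta_1\ne0$, take $e_1$ parallel to $\eta$. Then $G$ splits, and counting dimensions shows that $G_0$ is Cayley. If $\eta_1=0$, then $\pa_\eta G$ has degree $a\ge1$. By (iii), $\pa_1^{a-1}\pa_\eta=\pa_e$ on $\cT$ for some $e$. Hence $\pa_eG-\pa_1^{a-1}\pa_\eta G$ has zero gradient, and a multiple of $e$ satisfies \eqref{kp}.

Call $G$ \emph{special} if $j=1$, or if \eqref{split} holds with $\deg h=j+1$. If $G$ is special and $\cP=\cT+\rr G$ or $\cP=\cT+\rr(\xi_{d+1}+G)$, then $P$ is exceptional. To see this, let $G_0=G$ when $j=1$. Up to a constant factor, $P$ differs from $G$ or $\xi_{d+1}+G$ by an element of $\cT\otimes\mathbb C$. So its part in the variables of $G_0$ is $(1+\pa_\zeta)G_0$ plus a constant, with $\zeta$ complex. On $\cT_{G_0}\otimes\mathbb C$ we have $\log(1+\pa_\zeta)=\pa_{\zeta'}$, as in (iii), so this part is $G_0(\cdot+\zeta')$ plus a constant. If $j\ge2$, a complex translation of $\xi_1$ removes the term of degree $j$ from the part in $\xi_1$.

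\emph{Step 2: $\cP$ is tight.} If $\cP^\flat$ has codimension $a$, it has $n-a$ variables, and the directions that annihilate it satisfy $\pa_e\cP\subset\rr$. If $a\ge2$, (ii) gives (S)(a). If $a=1$, then $\cP=\cP^\flat+\rr(\xi_n+G)$, and Step 1 applies with $d=n-1$. Either $G$ is special, or \eqref{split} with $\deg h\le j$ gives (S)(b), or \eqref{kp} and (ii) give (S)(c).

From now on $\cP$ is not tight. Let $\cQ$ be a minimal invariant space between $\cK$ and $\cP$ that is not tight, and let $d=v(\cQ)$. Every invariant hyperplane of $\cQ$ containing $\cK$ is tight, so it has $d$ variables and $\dim\cQ=j+d+1$. If a nonzero direction $e\in\rr^d$ annihilated $\cQ^\flat$, the kernel of $\pa_e$ would be such a hyperplane with fewer variables. Hence $\cT=\cQ^\flat$ is tight with $d$ variables, $\cQ=\cT+\rr G$, and Step 1 applies. Write $M=\wt P(\xi)$.

\emph{Step 3: $d<n$.} First, $\cP$ is thin whenever it contains a Cayley polynomial in $d$ variables with $2\le d<n$. If the polynomial is not quadratic, Lemma \ref{cayley}(a) gives $\rho_d\lesssim M/\wt{\xi_1}$ and $\rho_1\lesssim\wt{\xi_1}$. If it is quadratic, diagonalize it and at each point order the $d$ coordinates so that $\xi_d$ has the largest modulus. Then $\rho_d\lesssim M/\wt{\xi_d}$ and $\rho_1\lesssim\wt{\xi_d}$. This settles $j=1$, where $d\ge2$ because $\cP$ contains no square.

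For $j\ge2$, order monomials lexicographically, with later triangular variables dominant. The leading monomials of $\cQ$ are closed under division, and there are more than $j+d$ of them. So some $q\in\cQ$ has leading monomial $\xi_i\xi_{i'}$ with $i\ge2$ and $i'\le i$. The widths defined by $q$ and $\pa_iq$ have product $\lesssim M$. If $i'=i$, one of them is $\lesssim M^{1/2}$, as is $\wt{\xi_1}$. In either case $\cP$ is thin.

\emph{Step 4: $d=n$ and $j=1$.} If $\cP=\cQ$, then $P$ is exceptional. Otherwise choose $G_2\in\cP\setminus\cQ$ of least degree. Its derivatives lie in $\cQ$, so $\pa_\eta G_2\equiv\lambda(\eta)G$ modulo $\cT$ for a linear form $\lambda$. Let $L$ be the space of linear forms in $\cT$, and let $Z=\{e:\pa_e\cT\subset\rr\}$. For any Cayley polynomial $G'$ with $\cT_{G'}=\cT$, the map $e\mapsto\pa_eG'$ is, modulo constants, a bijection $Z\to L$.

Suppose $\lambda=0$. Put $G_1=G$ and $G_c=c_1G_1+c_2G_2$ for $|c|=1$. The space $\cT+\rr G_c$ is not tight. By Step 3 we may assume that it is minimal, so that every $G_c$ is Cayley. If $\cT$ consists of affine functions, then $|\nabla G_c|\gtrsim|\xi|$ for large $\xi$, uniformly in $c$, and (J) holds with $b=n$.

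Otherwise $W=\{e\in Z:\pa_eL=0\}$ is nonzero by Lemma \ref{cayley}(a). By the symmetry of second derivatives, $e\mapsto\pa_eG_c$ maps $W$ onto $L_0=\{\ell\in L:\ell(Z)=0\}$ for each $c$. Varying $c$ for fixed $e$ shows that $\dim L_0\ge2$. Start triangular coordinates for $\cT$ with a basis $\xi_1,\dots,\xi_b$ of $L_0$. For large $A$ the gradient of $G_c$ along $W$ has size $\gtrsim A$, uniformly in $c$. So $(G_1,G_2)$ has a $2\times2$ minor $\gtrsim A^2$ along $W$, while $W$ annihilates $L_0$. The directions in $W$ are also constant in the coordinates $u$, and (J) follows.

Suppose $\lambda\ne0$. Comparing mixed derivatives of $G_2$ shows that $\pa_\eta G\in\cT^\flat$ when $\lambda(\eta)=0$. So $\cT^\flat$ has codimension one, and $\dim L=\dim Z=1$. The space $\cQ+\rr G_2$ contains no further linear forms. By duality the maximal ideal of its algebra of operators has one generator, so the algebra is $\rr[z]/(z^{n+3})$. The algebra of $\cT$ is the quotient $\rr[z]/(z^{n+1})$. By (iii) we can choose coordinates with $\pa_i=z^i+O(z^{n+1})$. The coefficients in
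\[
\exp(\xi\cdot\pa)=\sum_{i=0}^{n+2}u_i(\xi)z^i
\]
form the basis of $\cQ+\rr G_2$ dual to $(z^i)$, and $u_1,\dots,u_n$ have the form \eqref{tri}.

We claim that $r=\max_i|\xi_i|^{1/i}\lesssim M^{1/3}$. If not, replace $z$ by $z/r$, use $|u_i|\lesssim M$, and pass to a limit. This gives
\[
\exp\Big(\sum_{i=1}^na_iz^i\Big)\equiv(1-\alpha_1z)(1-\alpha_2z)\pmod{z^{n+3}}
\]
with $a\ne0$ and $\alpha_1,\alpha_2\in\mathbb C$. Taking logarithms gives $\alpha_1^k+\alpha_2^k=0$ for $k=n+1,n+2$. This forces $\alpha_1=\alpha_2=0$, a contradiction. Thus $\wt u_1\wt u_2\lesssim M$, and $\cP$ is thin.

\emph{Step 5: $d=n$ and $j\ge2$.} Suppose \eqref{kp} holds with $e=e_n$. Put $B=\wt{\xi_1}\lesssim M^{1/2}$, so that we have a width $\rho_1\lesssim B$. Put
\[
\Delta=G-(\xi_1+c)\pa_1G,\qquad\xi''=(\xi_2,\dots,\xi_{n-1}).
\]
Then $\pa_n\Delta=0$ and $\wt\Delta\lesssim BM$. The space $\cT'=\cT\cap\ker\pa_n$ is tight with $n-1$ variables, and contains the $\xi''$-derivatives of $G$. Choose a nonzero $e$ in the $\xi''$-space with $\pa_e\cT'\subset\rr$; the last vector of a triangular system for $\cT'$ will do. Then $\pa_eG=\ell_e(\xi'')+k_e(\xi_1)$ with $\ell_e$ linear, and
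\[
b_e:=\pa_e\Delta=\ell_e+k_e-(\xi_1+c)k_e'.
\]
By (ii) we may take $e_{n-1}=e$, which gives $\rho_{n-1}\lesssim BM/\wt b_e$.

If $\ell_e=0$, then $\deg k_e\ge2$, since no nonzero combination of $\pa_eG$ and $\pa_nG$ is constant. So $\wt b_e\gtrsim B^2$ and $\rho_1\rho_{n-1}\lesssim M$. If $\ell_e\ne0$ and $\ell_e(e)=0$, then $b_e$ gives a width $\rho_i\lesssim\wt b_e$ with $1<i<n-1$. So $\rho_1\rho_i\rho_{n-1}\lesssim B^2M\lesssim M^2$.

If $\ell_e(e)\ne0$, start a triangular system for $\cT'$ with $\xi_1,\ell_e$. As $n-1\ge3$, its last vector $e'$ is another admissible choice of $e$, and $\ell_{e'}(e)=\ell_e(e')=0$. We may assume that $\ell_{e'}(e')\ne0$. At a given point suppose, by symmetry, that $\wt b_{e'}\le\wt b_e$. Taking $e_{n-2}=e'$ and $e_{n-1}=e$ gives $\rho_{n-2}\lesssim\wt b_e$, and again $\rho_1\rho_{n-2}\rho_{n-1}\lesssim M^2$. So \eqref{kp} implies that $\cP$ is thin.

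Now suppose \eqref{split} holds. If $\deg h\le j$, then $G_0\in\cP$, and $\cP$ is thin by Step 3. Otherwise $G$ is special, and we are done unless $\cP\ne\cQ$. In that case take $G_2\in\cP\setminus\cQ$ with derivatives in $\cQ$. Every element of $\cQ$ is a function of $\xi_1$ plus a function of $\xi'=(\xi_2,\dots,\xi_n)$. Hence $\pa_1\pa_iG_2$ is constant for $i>1$, and
\[
G_2=k(\xi_1)+\xi_1\ell(\xi')+b(\xi')
\]
with $\ell$ linear. The coefficient of $G$ in each first derivative of $G_2$ therefore vanishes. So these derivatives lie in $\cT$, and $\deg k\le j+1$. Subtracting a multiple of $G$, we arrange that $\deg k\le j$. Then no $\pa_\eta G_2$ has degree $j$ in $\xi_1$, so $G_2$ is not special. Applying Step 3 or the cases just treated within $\cT+\rr G_2$ shows that $\cP$ is thin.
\end{proof}

\section{Sharpness}\label{examples}

We prove Proposition \ref{sharp}. Assume that $0\in X$, and let $\chi\in C_c^\infty(X)$ equal $1$ near $0$. On $\rr^d\times\rr$ put
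\[
v(x,t)=M^{-d}\int e^{i(x\cdot\xi-t|\xi|^2)}a(|\xi|/M)\,d\xi,
\]
where $a\ge0$ is a bump function supported in $(1,2)$. Then $\|v(t)\|_2\simeq M^{-d/2}$ and $|v|+M^{-1}|\nabla_xv|\lesssim(M^2|t|)^{-d/2}$. Unless $|x|\simeq M|t|$, these functions are also $O((1+M|x|+M^2|t|)^{-N})$ for every $N$.

\subsection{$p\le\frac{2n}{n-3}$}
Let $d=n-1$, $P(D)=D_t+|D_x|^2$ and $u=\chi v$. Then $\|u\|_p\gtrsim M^{-(d+2)/p}$. The function $P(D)u$ is $O(M^{1-d/2})$, and is $O(M^{-N})$ unless $|t|\simeq M^{-1}$. So $\|P(D)u\|_p\lesssim M^{1-d/2-1/p}$, and \eqref{main} forces $n/p\ge(n-3)/2$.

\subsection{$p\ge\frac{2(n-1)}{n+2}$}
Let $p<2$, $\theta=\frac1p-\frac12$, $d=n-2$ and
\[
P(D)=D_t+|D_x|^2-iD_y^2,\qquad y\in\rr.
\]
With $B^2=M^{1+\ep}$ put $w(y,t)=B^{-1}\int e^{iy\eta-t\eta^2}a(\eta/B)\,d\eta$. Let $u=\chi\,\rho(M^2t)vw$, where $\rho$ is smooth, vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Terms with a derivative of $\chi$ are $O(M^{-N})$. Indeed, $w$ is negligible if $t\ge M^{-1-\ep/2}$ or $|y|\gtrsim1$, and at earlier times $v$ is negligible if $|x|\gtrsim1$. Thus
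\[
\|P(D)u\|_p\lesssim B^{-1/p}M^{2-(d+2)/p}.
\]
For $t\simeq B^{-2}$ we have $\|w(t)\|_p\simeq B^{-1/p}$. The $L^2$ and $L^\infty$ bounds for $v$ give $\|v(t)\|_p\gtrsim M^{-d/p}(M^2t)^{d\theta}$. Hence
\[
\|u\|_p/\|P(D)u\|_p\gtrsim M^{(1-\ep)(d\theta+1/p)-2},
\]
and \eqref{main} forces $(n-1)\theta\le3/2$. \qed

\section{Initial Decomposition}\label{decomp}

Assume that $v(\cP)=n\ge1$. Let $\Phi$ be the vector of real and imaginary parts of the $\pa^\alpha P$, normalized so that $|\Phi|\ge1$. Let $F$ range over a bounded set of smooth functions supported in $\{\frac12\le|w|\le2\}$. For $\nu\ge3$ put $p_\nu=\frac{2\nu}{\nu-3}$, so that $\frac12-\frac1{p_\nu}=\frac3{2\nu}$.

\begin{prop}\label{dyadic}
For $M\ge1$ and $\ep>0$,
\[
\|F(\Phi/M)\|_{M_{p_\nu}}\lesssim_\ep M^{1+\ep}
\]
with $\nu=\max(n,3)$. If $n\ge4$ and $P$ is not exceptional, the same holds with $\nu=n-1$.
\end{prop}

We deduce this from an affine invariant estimate. Fix a degree bound, a bounded open semialgebraic set $\mathcal O$ in a Euclidean space, and a bounded subset $\mathcal F$ of $C_c^\infty(\mathcal O)$. Fix a smooth $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[\frac32,\infty)$. For an ellipsoid $\Omega$ with center $c$, let $\|\cdot\|_\Omega$ be the norm with unit ball $\Omega-c$, and put $\chi_\Omega(\xi)=\chi(\|\xi-c\|_\Omega)$.

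A \emph{configuration} consists of a real polynomial map $\Psi$ obeying the degree bound, a function $F_0\in\mathcal F$, an ellipsoid $\Omega$, and an ellipsoid $Y$ centered at $0$. Put
\[
S=\{\xi:\Psi(\xi)\in\mathcal O,\ \|\xi-c\|_\Omega<2\},\qquad\|\eta\|_\xi^2=|\Psi'(\xi)\eta|^2+\|\eta\|_\Omega^2,
\]
and let $E_\xi$ be the unit ball of $\|\cdot\|_\xi$. We require that $S\ne\emptyset$ and that $Y\subset E_\xi$ for all $\xi\in S$. The multiplier of the configuration is $m=F_0(\Psi)\chi_\Omega$. Let $R$ be the least number with $\Omega-c\subset RY$, and put
\[
V_l=\sup_{\xi\in S}\ \min_{\dim L=l}\frac{|E_\xi\cap L|}{|Y\cap L|},
\]
where $L$ runs over linear subspaces. Then $1\le V_l\le R^l$. In coordinates where $Y$ is the unit ball, $V_l\lesssim A$ if $\Psi'$ has an $l\times l$ minor of size $\gtrsim A^{-1}$ at each point of $S$.

\begin{prop}\label{mult}
Let $3\le\nu\le n$ be an integer and $\ep>0$. Uniformly over configurations,
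\[
\|m\|_{M_{p_\nu}}\lesssim_\ep R^\ep\,V_n^{1/\nu}\,V_{n-\nu+3}^{1/(2\nu)}.
\]
Moreover $\|m\|_{M_\infty}\lesssim V_n^{1/2}$ for every $n\geq 1$.
\end{prop}

\begin{proof}[Proof that Proposition \ref{mult} implies Proposition \ref{dyadic}]
By \eqref{tri}, $|\xi|\lesssim M^C$ where $|\Phi|\le3M$. So we take $\Omega$ to be a large ball, and will have $R\lesssim M^C$. The map $\Psi$ consists of $\Phi/M$ and the arguments of the further cutoffs below. The set $\mathcal O$ is a product of balls and annuli slightly larger than their supports. We use throughout that each $\pa_i\Phi$ is a fixed linear function of $\Phi$.

Take triangular coordinates. For dyadic $y$ let $w_y=(M^{-1}y^i\pa_n^i\Phi)_{i\ge1}$. If $\chi_0$ is a bump function equal to $1$ near $0$, then
\[
1=\sum_y\big(\chi_0(w_y)-\chi_0(w_{2y})\big).
\]
Each term is a fixed smooth function of $w_y$, supported where $|w_y|\simeq1$. Since $\pa_nu_n=1$, only $1\lesssim y\lesssim M$ contribute.

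Next take a finite list of widths with indices less than $n$, including those defined by the $u_i$. For each polynomial $q$ in a numerator or denominator, localize to $\wt q\simeq A_q$, with $A_q$ dyadic, by a smooth function of $(\pa^\alpha q/A_q)_\alpha$. These cutoffs are independent of $\xi_n$. In all there are $O(\log^C(2M))$ pieces. On each piece $|\pa_i\Psi|\lesssim1$ for $i<n$, and $|y\pa_n\Psi|=|w_y|\simeq1$. So we may give $Y$ the semiaxes $c_0,\dots,c_0,c_0y$, with $c_0$ a small constant.

If $q$ defines a width $\rho_i$, then at each point of $S$ some component $\pa^\alpha q/A_q$ has $\xi_i$-derivative of size $\gtrsim\rho_i^{-1}$. This component is independent of later variables. Relative to $Y$, the matrix $\Psi'$ thus has a triangular submatrix with diagonal entries of size $\gtrsim\rho_1^{-1},\dots,\rho_{n-1}^{-1},1$. Its principal minors give $V_l\lesssim M^{l-1}$. Proposition \ref{mult} now proves the first assertion, since $\frac{n-1}n+\frac2{2n}=1$. For $n\le2$ we use its $M_\infty$ bound.

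For the second assertion it suffices to obtain
\begin{equation}\label{gain}
V_n\lesssim M^{n-2},\qquad V_4\lesssim M^2,
\end{equation}
since $\frac{n-2}{n-1}+\frac2{2(n-1)}=1$. If $\cP$ is thin, the construction above gives \eqref{gain}. Here the ellipsoids $Y$ for the various coordinate systems are comparable, because $e_n$ is common to them.

In case (S) take $\Psi=(\Phi/M,\xi_1/M^{1/j})$, whose last component is bounded on the support. Give $Y$ the semiaxes $c_0y_i$, where $y_n=M$ and, in the three subcases respectively,
\[
y_{n-1}=M,\qquad y_1=M^{1/j},\qquad y_{n-1}=M^{1/2}.
\]
All other $y_i$ equal $1$. Then $Y\subset E_\xi$. The functions $\xi_1/M^{1/j},u_2/M,\dots,u_n/M$ give a triangular matrix with diagonal entries $\gtrsim M^{-1}$. Those with indices $1,n-1,n$ have product $\gtrsim M^{-1}$, and \eqref{gain} follows.

In case (J) localize to $1+|(\xi_1,\dots,\xi_b)|\simeq A$. Let $\Psi=(\Phi/M,(1,\xi_1,\dots,\xi_b)/A)$, and let $Y$ be a ball of radius $c_0$. For bounded $A$, the functions $\xi_1/A,\xi_2/A$ and $u_i/M$ give \eqref{gain}. For large $A$, the functions $G_1/M,G_2/M,\xi_i/A,\xi_{i'}/A$ have a minor $\gtrsim M^{-2}$, which bounds $V_4$. The same holds in the coordinates $u$. There we adjoin $n-4$ of the $u_i/M$ to get a Jacobian $\gtrsim M^{2-n}$. Since $\xi\mapsto u$ has Jacobian $1$, this bounds $V_n$.
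\end{proof}

\section{$L^2$ Estimates}\label{L2}

\begin{lem}\label{crude}
Every configuration satisfies $\|m\|_{M_\infty}\lesssim V_n^{1/2}$.
\end{lem}

\begin{proof}
Make $Y$ the unit ball. Adjoin to $\Psi$ an affine map taking $\Omega$ to the unit ball, and call the result $\Psi_*$. On $S$ it is bounded and $\|\Psi_*'\|\le1$. By continuity, $S$ contains a ball of fixed radius about each point of $\supp m$. A polynomial of bounded degree that is bounded on such a ball has bounded derivatives there. So the derivatives of $m$ are bounded, and the Cauchy--Schwarz inequality and Plancherel's theorem give $\|\check m\|_1\lesssim|S|^{1/2}$.

At each point of $S$, some $n$ components of $\Psi_*$ have Jacobian $\gtrsim V_n^{-1}$. By B\'ezout's theorem they take each value at boundedly many regular points. Changing variables gives $|S|\lesssim V_n$.
\end{proof}

\begin{prop}\label{exc}
If $P$ is exceptional, $1<p\le2$ and $\theta=\frac1p-\frac12<\frac2n$, then \eqref{main} holds.
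\end{prop}

\begin{proof}
A complex translation of $P$ conjugates $P(D)$ by an exponential, and so preserves \eqref{main}. Thus we may assume that $P(D)$ is $H(D)$ on $\rr^d$ or $D_t+H(D)$ on $\rr^d\times\rr$, with $d\le n$. In the first case we regard $u$ and $f=P(D)u$ as independent of $t$, and omit norms in $t$. Put $\gamma=\operatorname{Im}H$. Let $\Phi_1=(1,\nabla G_0)$, with $\xi_1,\dots,\xi_1^j$ adjoined if $h$ is present. Take a dyadic partition $1=a_0+\sum_{M\ge M_0}a_M$, where $a_M=F(\Phi_1/M)$ is real, $a_0$ has compact support, and $M_0$ is large.

On $\supp a_M$ we have $|\nabla\operatorname{Re}H|\simeq M$, and all higher derivatives of $H$ are $O(M)$. Let $T=M^{\ep-1}$. If $\ep$ is small, then $T\gamma$ and its derivatives are bounded there. For $0\le s,s'\le T$ the multiplier
\[
K_{s,s'}=a_M^2e^{-isH-is'\overline H}=a_M^2e^{(s-s')\gamma}e^{-i(s+s')\operatorname{Re}H}
\]
is therefore bounded.

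To estimate its kernel, write $a_M^2$ by Fourier inversion as an average of functions $e^{i\lambda\cdot\Phi_1/M}$, and apply Lemma \ref{cayley}(b) in the variables of $G_0$. If $h$ is present, integrate trivially over $|\xi_1|\lesssim M^{1/2}$. This bounds the kernel by $CM^\ep(s+s')^{-d/2}$. By interpolation,
\[
\|K_{s,s'}(D)\|_{L^p\to L^{p'}}\lesssim M^\ep(ss')^{-d\theta/2}.
\]
If $s=T$ or $s'=T$, then for bounded $x$ the phase $x\cdot\xi-(s+s')\operatorname{Re}H$ has gradient $\simeq M^\ep$ and higher derivatives $O(M^\ep)$. The kernel is then $O(M^{-N})$ on bounded sets.

Duhamel's formula, with multipliers acting in $x$, gives
\begin{align*}
a_Mu(t)&=e^{-iTH}a_Mu(t-T)+i\int_0^Te^{-isH}a_Mf(t-s)\,ds\\
&=e^{iTH}a_Mu(t+T)-i\int_0^Te^{is'H}a_Mf(t+s')\,ds'.
\end{align*}
Take the inner product of the two expressions. Since $u$ and $f$ have bounded support,
\[
\|a_Mu(t)\|_2\lesssim M^\ep\int_{-T}^T|s|^{-d\theta/2}\|f(t+s)\|_p\,ds+M^{-N}\sum_\pm\|u(t\pm T)\|_p.
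\]
As $d\theta<2$, the factors $M^\ep T^{1-d\theta/2}$ are summable for small $\ep$. Thus
\[
\|(1-a_0)u\|_{L^p_tL^2_x}\lesssim\|f\|_p+M_0^{-1}\|u\|_p.
\]
Finally $|\hat u|\lesssim\|f\|_1/\wt P$ by the division formula \eqref{division} below, and $a_0/\wt P\in L^2(\rr^n)$. So $\|a_0u\|_2\lesssim_{M_0}\|f\|_p$. H\"older's inequality on $X$ and a large choice of $M_0$ give \eqref{main}.
\end{proof}

\section{Decoupling for Polynomial Cutoffs}\label{dec}

We prove Proposition \ref{mult}. Lemma \ref{crude} covers $\nu=3$, so let $\nu\ge4$. Put $p=p_\nu$, $\theta=\frac3{2\nu}$, $l=n-\nu+3$, $\|\cdot\|=\|\cdot\|_{M_p}$ and
\[
\gamma(r)=2r\theta-\min(r\theta,2/p).
\]
We use the following form of \cite[Theorem 1.1]{BD}. Let $Q$ be a nondegenerate quadratic form on $\rr^r$. Let $u_i$ be points in a bounded set, with $O(1)$ of them in each ball of radius $\delta$. If $\hat f_i$ is supported where $|u-u_i|\lesssim\delta$ and $|w-Q(u)|\lesssim\delta^2$, then
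\begin{equation}\label{BD}
\Big\|\sum f_i\Big\|_p\lesssim_\ep\delta^{-\gamma(r)-\ep}\Big(\sum\|f_i\|_p^p\Big)^{1/p}.
\end{equation}
By Fubini's theorem, further unrestricted frequency variables may be present.

\subsection{The Decoupling Step}

\begin{lem}\label{step}
Let $\Gamma=\{(x,g(x))\}\subset\rr^k\times\rr^{n-k}$ be a smooth graph. Suppose that every linear combination of the components of $g$ has Hessian of rank at most $r$ near $x_0$, and that $\Hess g_1(x_0)$ has rank $r$. (Take $r=0$ if $k=n$.) For small $\sigma$ there are smooth functions $\beta_\tau$, supported over any prescribed neighborhood of $x_0$, with the following properties. We have $\|\beta_\tau\|\lesssim1$, and $\sum\beta_\tau=1$ near the part of $\Gamma$ over a fixed closed ball about $x_0$. For every multiplier $m$,
\[
\Big\|\sum\beta_\tau m\Big\|\lesssim_\ep\sigma^{-\kappa-\ep}\max_\tau\|\beta_\tau m\|.
\]
Either of the following may be arranged.
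\begin{itemize}
\item[(A)] $\kappa=\gamma(r)$, and each $\supp\beta_\tau$ is within $O(\sigma)$ of a $(k-r)$-plane whose part over a fixed neighborhood of $x_0$ lies in $\Gamma$.
\item[(B)] $\kappa=\gamma(r)+2(k-r)\theta$, and each $\supp\beta_\tau$ is within $O(\sigma)$ of a point of $\Gamma$.
\end{itemize}
\end{lem}

\begin{proof}
If $r=0$, then $g$ is affine and one cutoff gives (A). Let $r\ge1$. Rotate so that $x=(u,v)\in\rr^r\times\rr^{k-r}$ with $\pa_u^2g_1(x_0)$ invertible. Use $s=\pa_ug_1$ and $v$ as coordinates, and put $\psi(s,v)=s\cdot u-g_1(u,v)$. Then $u=\pa_s\psi$, and $\pa_s^2\psi$ is invertible. Also $-\pa_v^2\psi$ is the Schur complement in $\Hess g_1$, which vanishes. So $\psi$ is affine in $v$, and the level sets of $s$ are planes tangent to $\ker\Hess g_1$.

Since $\Hess(g_1+tg_i)$ has rank at most $r$ for small $t$, the quadratic form $\Hess g_i$ vanishes on this kernel. Hence $g$ is affine on these planes.

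Write $y=(y_1,y')$ and $g=(g_1,g')$. For $\tau\in\sigma\mathbb Z^r$ put
\[
\beta_\tau=\phi(x)\,\zeta\Big(\frac{s-\tau}\sigma\Big)\,\omega\Big(\frac{y_1-g_1}{\sigma^2},\frac{y'-g'}\sigma\Big).
\]
Here $\phi$ and $\omega$ are bump functions equal to $1$ near $x_0$ and $0$, and the integer translates of the bump function $\zeta$ sum to $1$. By Taylor's formula, $\beta_\tau$ has bounded support and bounded derivatives in the affine coordinates
\[
\frac{u-\pa_s\psi(\tau,v)}\sigma,\quad v,\quad\frac{y_1-\tau\cdot u+\psi(\tau,v)}{\sigma^2},\quad\frac{y'-g'(\pa_s\psi(\tau,v),v)}\sigma.
\]
So $\|\check\beta_\tau\|_1\lesssim1$. The same holds for slightly larger cutoffs $\beta_\tau^*$, equal to $1$ on $\supp\beta_\tau$. These have bounded overlap, so interpolation between $L^2$ and $L^\infty$ gives $\sum\|\beta_\tau^*(D)f\|_p^p\lesssim\|f\|_p^p$. For (A) it thus suffices to show that the supports of the $\beta_\tau$ decouple in $\ell^p$ with constant $O(\sigma^{-\gamma(r)-\ep})$.

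We use the iteration of \cite{PS}, first confining the auxiliary variable to a small set as in \cite{ACPS,Be}. Let $\delta=\sigma^{1/N}$. At a cost $\delta^{-C}$, with $C$ independent of $N$, localize $v$ smoothly to $|v-v_0|\lesssim\delta^2$ and divide the $\tau$ into groups of diameter $O(\delta^2)$. Consider a group within $O(\rho)$ of a point $s_0$, where $\sigma/\delta\le\rho\le\delta^2$. Write $s=s_0+\rho t$ and $A=\pa_s^2\psi(s_0,v_0)$. On the corresponding supports,
\[
\frac{u-\pa_s\psi(s_0,v)}\rho=At+O(\delta^2),\qquad
\frac{y_1-s_0\cdot u+\psi(s_0,v)}{\rho^2}=\tfrac12At\cdot t+O(\delta^2).
\]
The left sides are affine coordinates. So \eqref{BD} separates the group into groups of diameter $O(\rho\delta)$. After $N-2$ steps each group has $O(1)$ members. The total cost is $O_N(\sigma^{-\gamma(r)-\ep/2-C/N})$, and a large $N$ gives (A).

For (B), split each $\beta_\tau$ by a smooth partition in $v$ at scale $\sigma$. Interpolation between $L^2$ and $L^\infty$ bounds the extra cost by $C\sigma^{-2(k-r)\theta}$.
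\end{proof}

\subsection{Induction on Scales}

For a configuration put $\mathcal W=R^\ep V_n^{1/\nu}V_l^{1/(2\nu)}$. By Lemma \ref{crude}, $\|m\|/\mathcal W$ is bounded when $R$ is bounded. Suppose it is not bounded overall. For each large integer $\mu$ choose a configuration that attains at least half of its supremum over $R\le\mu$. Then $R_\mu\to\infty$, and every configuration with $R'\le R_\mu$ satisfies
\begin{equation}\label{extremal}
\|m'\|\le2(\mathcal W'/\mathcal W_\mu)\|m_\mu\|.
\end{equation}
By affine changes of variables, arrange that $\Omega_\mu$ is centered at $0$ and that $Y_\mu$ is the ball of radius $1/R_\mu$. All the $m_\mu$ are then supported in $\{|\xi|\le2\}$.

Fix a nonprincipal ultrafilter. Limits in $\mu$, and the phrase ``for most $\mu$'', refer to it. Call a compact set $K$ \emph{negligible} if for every $\eta>0$ there is $\beta\in C_c^\infty$, equal to $1$ near $K$, with $\lim\|\beta m_\mu\|/\|m_\mu\|\le\eta$. The ball $\{|\xi|\le2\}$ is not negligible. We obtain a contradiction by showing that every compact semialgebraic set is negligible.

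We use the following gluing rule. If $K$ is compact, $K_0$ is negligible, and each point of $K\setminus K_0$ has a negligible neighborhood in $K$, then $K$ is negligible. To see this, choose $\beta_0$ for $K_0$, and cover the part of $K$ outside the interior of $\{\beta_0=1\}$ by finitely many negligible sets. Choose their cutoffs $\beta_1,\beta_2,\dots$ in turn, each with a tolerance that is small in terms of the norms of the earlier ones. Then $\sum_i\beta_i\prod_{i'<i}(1-\beta_{i'})$ is a suitable cutoff for $K$.

We induct on the dimension $k\ge0$, the empty set being negligible. For the facts about semialgebraic sets see \cite{BCR}. By stratification and gluing, it suffices to treat a graph $\Gamma$ over a closed cube $Q\subset\rr^k$, with $g$ analytic and semialgebraic near $Q$. Let $r$ be the largest rank on $Q$ of the Hessian of a linear combination of the components. After a rotation, $\Hess g_1$ has rank $r$ outside a closed semialgebraic set of smaller dimension. Put $\lambda=\log(1/\sigma)$ and $\sigma_*=\lambda^2\sigma$.

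\begin{lem}\label{lift}
There are a nonzero polynomial $q$ on $\rr^k$ and a sequence of scales $\sigma\to0$ as follows. If $x_0$ is interior to $Q$ and $q(x_0)\ne0$, there is a ball $B$ about $x_0$ such that, for small $\sigma$ in the sequence and most $\mu$, the following holds. Whenever $\xi=(x,y)\in S_\mu$, $x\in B$ and $|y-g(x)|\le\lambda\sigma$, there are vectors $a_1,\dots,a_k$ with
\[
\|(e_i,a_i)\|_\xi\le\lambda,\qquad|a_i-\pa_ig(x)|\le\sigma_*.
\]
\end{lem}

\begin{proof}
We may assume that $k\ge1$. With $\Psi_*$ as in Lemma \ref{crude}, put $J=(\Psi_*,(y-g(x))/(\lambda\sigma))$. This map is bounded on the set of $\xi$ in question. Let $Z_i$ be the set of $x\in Q$ over which there is such a $\xi$ with $|J'(\xi)(e_i,a)|>\lambda$ for all $a$. It is semialgebraic, with complexity bounded independently of $\mu$ and $\sigma$.

Choose such a point $(x,y(x))$ semialgebraically, again with bounded complexity. The function $J(x,y(x))$ has $x_i$-derivative of length greater than $\lambda$ almost everywhere on $Z_i$. On each line parallel to $e_i$, its components are bounded and have boundedly many monotone pieces. Hence $|Z_i|\lesssim\lambda^{-1}$.

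Each point of $Z=\bigcup Z_i$ is therefore within $O(\lambda^{-1/k})$ of $\pa Z$. This boundary lies in the zero set of a polynomial $q_{\mu,\sigma}$ of bounded degree whose coefficient vector has length $1$. So $|q_{\mu,\sigma}|\lesssim\lambda^{-1/k}$ on $Z$. Take the limit of these polynomials in $\mu$, and then along a sequence $\sigma\to0$, to obtain $q\ne0$. A small closed ball on which $q$ does not vanish misses $Z$ for small $\sigma$ in the sequence and most $\mu$.
\end{proof}

By induction and gluing, it remains to find a negligible neighborhood in $\Gamma$ of $(x_0,g(x_0))$, where $x_0$ is as in Lemma \ref{lift} and $\Hess g_1(x_0)$ has rank $r$. Apply Lemma \ref{step} well inside $B$. Use (A) if
\begin{equation}\label{choice}
r\theta<\min(k,\nu-3)/\nu,
\end{equation}
and use (B) otherwise. Since $2/p=(\nu-3)/\nu$, we have
\begin{equation}\label{cost}
\kappa\le\frac k\nu\ \text{ in (A)},\qquad\kappa\le\frac{2k}\nu+\frac{(k-\nu+3)_+}\nu\ \text{ in (B)}.
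\end{equation}

Fix $\sigma$ and $\tau$, and drop the index $\mu$. For most $\mu$ we have $R\ge\sigma^{-2}$. In (A), let $W$ be the direction of the $(k-r)$-plane. Let $\Pi$ be the ellipsoid with semiaxes $c_0$ along $W$ and $\sigma$ along $W^\perp$, where $c_0$ is a small constant. In (B), let $W$ be the tangent space of $\Gamma$ at the given point, and let $\Pi$ be the ball of radius $\sigma$.

Cover $\supp\beta_\tau\cap\supp\chi_\Omega$ by $O(1)$ ellipsoids $\Omega'$ centered in this set, with
\[
\|\eta\|_{\Omega'}^2=16\big(\|\eta\|_\Omega^2+\|\eta\|_\Pi^2\big).
\]
Keep $\Psi$ and $F_0$, and mark the new objects with primes. Then $S'\subset S$. The partition used in the gluing rule gives $\|\beta_\tau m\|\lesssim\max\|m'\|$. We discard those $\Omega'$ for which $S'$ is empty.

Every $\xi=(x,y)\in S'$ has $x\in B$ and $|y-g(x)|\lesssim\sigma$. Unit vectors of $W$ are within $O(\sigma)$ of the tangent space of $\Gamma$ over $x$. Let $T_\xi$ be the span of the vectors in Lemma \ref{lift}. Since $\|\eta\|_\xi\le R|\eta|$ for all $\eta$, we obtain
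\begin{equation}\label{tangent}
\|\eta\|_\xi\lesssim\lambda|\eta|\ \text{ on }T_\xi,\qquad\|\eta\|_\xi\lesssim R\sigma_*|\eta|\ \text{ on }W.
\end{equation}
Define $Y'$ by
\[
\|\eta\|_{Y'}^2=CR^2\big(\sigma_*^2|\eta_W|^2+|\eta_{W^\perp}|^2\big).
\]
For large $C$, \eqref{tangent} and $R\ge\sigma^{-2}$ give $Y'\subset E_\xi'$ on $S'$. So we have a configuration. It satisfies $R'\lesssim\sigma_*R$, and hence $R'\le R$ for small $\sigma$.

We compare volumes by the min--max principle: if two Euclidean norms satisfy $N'\gtrsim N$, and $N'\ge tN$ on a subspace of dimension $a$, then the ratio of the volumes of their unit balls is $\lesssim t^{-a}$.

In (A), the norm $\|\cdot\|_\xi$ grows by a factor $\gtrsim\sigma_*^{-1}$ on $T_\xi\cap W^\perp$, which has dimension at least $r$. The ellipsoid $Y$ grows by such a factor along $W$. Hence
\[
V_n'\lesssim\sigma_*^kV_n,\qquad V_l'\lesssim V_l.
\]
In (B), the norm grows on all of $T_\xi$, and $\dim W=k$. Any $l$-dimensional subspace meets each of $T_\xi$ and $W$ in dimension at least $k+l-n=k-\nu+3$. Hence
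\[
V_n'\lesssim\sigma_*^{2k}V_n,\qquad V_l'\lesssim\sigma_*^{2(k-\nu+3)_+}V_l.
\]
In both cases \eqref{cost} gives $\mathcal W'\lesssim\sigma_*^{\kappa+\ep}\mathcal W$. By Lemma \ref{step} and \eqref{extremal},
\[
\lim_\mu\frac{\|\sum_\tau\beta_\tau m_\mu\|}{\|m_\mu\|}\lesssim\sigma^{-\kappa-\ep/2}\sigma_*^{\kappa+\ep}.
\]
The right side tends to $0$ with $\sigma$. So a fixed neighborhood of $(x_0,g(x_0))$ in $\Gamma$ is negligible. This closes the induction and proves Proposition \ref{mult}. \qed

\section{Bounds in Lebesgue Spaces}\label{end}

We prove Theorems \ref{lower} and \ref{upper}. If $v(\cP)<n$, we apply the result in $v(\cP)$ variables on parallel slices; the range of $p$ does not shrink when the dimension decreases. So assume that $v(\cP)=n$.

By \cite[Lemma 7.3.12]{Ho83} there is a smooth function $\Theta(Q,\zeta)\ge0$, defined for nonzero polynomials $Q$ of degree at most $\deg P$ and $\zeta\in\mathbb C^n$, with the following properties. It is homogeneous of degree $0$ in $Q$ and vanishes for $|\zeta|>1$. On its support $|Q(\zeta)|\gtrsim\wt Q(0)$. Finally, $\int\varphi(\zeta)\Theta(Q,\zeta)\,d\zeta=\varphi(0)$ for entire $\varphi$, where $d\zeta$ is Lebesgue measure on $\mathbb C^n$. For $u\in C_c^\infty(X)$ and $f=P(D)u$ this gives
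\begin{equation}\label{division}
\hat u(\xi)=\int_{|\zeta|\le1}b_\zeta(\xi)\hat f(\xi+\zeta)\,d\zeta,\qquad b_\zeta(\xi)=\frac{\Theta(P(\xi+\cdot),\zeta)}{P(\xi+\zeta)}.
\end{equation}
Here $\hat f(\cdot+\zeta)$ is the transform of $e^{-ix\cdot\zeta}f$, whose $L^p$ norm is $\lesssim\|f\|_p$. So \eqref{main} holds whenever the $b_\zeta$ are bounded in $M_p$.

Each $b_\zeta$ is a smooth function of $\Phi(\xi)$, homogeneous of degree $-1$, with uniform bounds on the unit sphere. Hence
\[
b_\zeta=\sum_{M=1,2,4,\dots}M^{-1}F_\zeta(\Phi/M),
\]
with $F_\zeta$ in a bounded set as in Proposition \ref{dyadic}. Interpolating that proposition with the trivial $L^2$ bound, and using duality, we see that the series converges in $M_p$ when $|\frac1p-\frac12|<\frac3{2\nu}$.

The choice $\nu=\max(n,3)$ proves Theorem \ref{upper}. The choice $\nu=n-1$ proves Theorem \ref{lower} when $P$ is not exceptional. For exceptional $P$ it follows from Proposition \ref{exc}, because $\frac3{2(n-1)}\le\frac2n$ for $n\ge4$. \qed

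\end{document}
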